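\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\A{\mathbb A}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\d{\delta}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SP}{Sp}

\title{Partial ovoids and Heilbronn's triangle problem in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every even $d\ge 4$ there are $n$ points in $[0,1]^d$ all of whose triangles have area at least $n^{-2/(d-1+1/33)-o(1)}$. This beats the random construction by a polynomial factor. In the unit square the same method gives area at least $n^{-2+5/112-o(1)}$.
\end{abstract}

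\maketitle

\section{Introduction}

Heilbronn's triangle problem in dimension $d$ is the following question. What is the largest number $\Delta_d(n)$ for which one can place $n$ points in $[0,1]^d$ so that any three of them span a triangle of area at least $\Delta_d(n)$? Choosing points at random and deleting a vertex from each small triangle gives $\Delta_d(n)\gtrsim n^{-2/(d-1)}$. In the other direction, three of the points always lie in a cube of side $O(n^{-1/d})$, so $\Delta_d(n)\lesssim n^{-2/d}$.

Cohen, Pohoata and Zakharov \cite{CPZ} proved that $\Delta_2(n)\le n^{-7/6+o(1)}$, and Maldague, Wang and Zakharov \cite{MWZ} proved that $\Delta_3(n)\lesssim n^{-2/3-c}$. Both proofs go through the minimal distance problem for point-line pairs. Logunov and Zakharov \cite{LZ} found that the trivial construction for that problem can be beaten by a power of $n$, and they pointed to this as a sign that Heilbronn's problem might also have better constructions. Pohoata \cite{P} then used number fields to determine the minimal distance exponent in the plane.

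For Heilbronn's problem itself, the random bound was improved by a logarithmic factor by Koml\'os, Pintz and Szemer\'edi \cite{KPS} in the plane. Lefmann \cite{L} extended this to
\[
\Delta_d(n)\gtrsim (\log n)^{1/(d-1)}n^{-2/(d-1)},
\]
which, as far as we know, is the best lower bound in the literature for every $d\ge3$. In the plane, a recent preprint of OpenAI \cite{O} shows that $\Delta_2(n)\gtrsim n^{-2+\eta}$ for an extremely small $\eta>0$. According to \cite{BG}, Niedbala Giraudin \cite{NG} obtained the value $\eta=1/177022$.

In this note we give a polynomial improvement in every even dimension.

\begin{theorem}\label{thm:main}
For every even $d\ge 4$ we have
\[
\Delta_d(n)\ge n^{-\frac{2}{d-1+1/33}-o(1)}.
\]
In the plane we have $\Delta_2(n)\ge n^{-2+5/112-o(1)}$.
\end{theorem}

These bounds are still far from the known upper bounds. The construction splits the coordinates into pairs, and it gives nothing new for odd $d$.

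The proof is in the next section and has two steps. First, we construct a set over $\F_p$ on which five symplectic areas vanish simultaneously with probability $O(p^{-7})$, instead of the expected $p^{-5}$. It is built from the classical Desarguesian partial ovoid, a set of pairwise non-orthogonal vectors in the symplectic space $\F_p^8$ (see \cite{Pav}). Second, we impose this set as a congruence condition on a random symplectic lattice over a number field and project the lattice to $\R^d$. The symplectic area of a triple of lattice points is an algebraic integer, which has to be zero if the projected triangle is small. The congruence condition makes this unlikely.

Triples which are collinear over the number field need a separate treatment. In the plane they project to collinear triples, and removing them costs a power of $n$. For $d\ge4$ they can be removed almost for free, because an irrational ratio differs from its Galois conjugates.

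Several ideas are borrowed. The use of a field norm of odd degree to make an alternating function vanish rarely comes from \cite{O}, as does the use of a quadric to control collinear triples. Totally real fields of large degree are used in \cite{P}, both to separate a non-zero quantity from zero and to make a convexity condition cheap. The restriction to a sphere goes back to Behrend \cite{B}.

\section{Proof}

Call a triple of points in $[0,1]^d$ \emph{$\d$-small} if it spans area less than $\d^2/10$. Let $n_d(\d)$ be the largest size of a subset of $[0,1]^d$ without $\d$-small triples. Put $\gamma_2=5/219$ and $\gamma_d=1/33$ for $d\ge4$. Since $2/(1+\gamma_2)=2-5/112$, Theorem \ref{thm:main} can be restated as follows.

\begin{theorem}\label{thm}
Let $d\ge2$ be even and let $\varepsilon>0$. Then $n_d(\d)\ge \d^{-(d-1+\gamma_d)+\varepsilon}$ for all sufficiently small $\d>0$.
\end{theorem}

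Over any commutative ring, let $\omega(v,w)=\sum_{i=1}^4(v_{2i-1}w_{2i}-v_{2i}w_{2i-1})$ be the standard symplectic form in eight variables. The \emph{symplectic area} of a triple is
\[
A(a,b,c)=\omega(b-a,c-a)=\omega(a,b)+\omega(b,c)+\omega(c,a).
\]
For $a,b,c\in\F_p^8$ define
\[
\kappa(a,b,c)=\begin{cases}p^2&\text{if }a=b=c,\\ 0&\text{if }A(a,b,c)\ne0,\\ p&\text{otherwise.}\end{cases}
\]

We write elements of $(\F_p^8)^5$ as $a=(a_0,\ldots,a_4)$. Given $X\subset(\F_p^8)^5$ and ratios $\rho_i=(\alpha_i:\beta_i)\in\PP^1(\F_p)$, let $S(\rho_0,\ldots,\rho_4)$ be the number of triples $(a,b,c)\in X^3$ such that
\begin{equation}\label{eq:ratio}
\beta_i(b_i-a_i)=\alpha_i(c_i-a_i),\qquad i=0,\ldots,4.
\end{equation}
We call the three ratios $(1:0)$, $(0:1)$, $(1:1)$ \emph{degenerate}.

We deduce Theorem \ref{thm} from two lemmas.

\begin{lemma}\label{lem1}
For every prime $p\ge5$ there is a set $X\subset(\F_p^8)^5$ of size $p^4(p-1)^4$ with the following properties, where the implied constants are absolute.
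\begin{itemize}
\item[(i)] We have $\sum_{a,b,c\in X}\prod_{i=0}^4\kappa(a_i,b_i,c_i)\lesssim p^{-2}|X|^3$.
\item[(ii)] Let $k$ be the largest number of times that a single degenerate ratio occurs among $\rho_0,\ldots,\rho_4$. If $k=0$ and $\rho_0=\rho_1$, then $S(\rho_0,\ldots,\rho_4)\lesssim p^{10}$. In all other cases $S(\rho_0,\ldots,\rho_4)\lesssim p^{9+2k}$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem2}
Let $d\ge2$ be even, and fix primes $N\ge d+3$ and $\ell\equiv1\pmod N$. Let $p\equiv1\pmod\ell$ be a prime, let $X$ be as in Lemma \ref{lem1} and let $\d,\tau\in(0,1]$. Then there is a random finite multiset $P\subset[0,1]^d$ with
\[
\E|P|\sim \d^{d/N}\cdot\tau\d^{-d}p^{-32}
\]
whose expected number of $\d$-small triples is $\lesssim\tau^3\d^{-d-2}p^{-98}+R+1$, where
\[
R=\begin{cases}\tau^{11/2}\d^{-4}p^{-71}&\text{if }d=2,\\ \d^{-d}p^{-56}\log^d(2/\d)&\text{if }d\ge4.\end{cases}
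\]
The implied constants depend only on $d,N,\ell$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm}]
Fix a prime $N\ge d+3$ with $2d/N<\varepsilon$ and a prime $\ell\equiv1\pmod N$. By the prime number theorem in progressions, for small $\d$ we can choose a prime $p\equiv1\pmod\ell$ and a number $\tau$ with
\[
p\sim\d^{-1/33},\ \ \tau=1\quad\text{if }d\ge4,\qquad\quad p\sim\d^{-5/219},\ \ \tau=p^{-54/5}\quad\text{if }d=2.
\]
Put $m=\tau\d^{-d}p^{-32}$. In both cases $m\sim\d^{-(d-1+\gamma_d)}$ and $\tau\d^{-1}\sim p^{33}$, so that $\tau^3\d^{-d-2}p^{-98}\sim m$. For $d\ge4$ it is clear that $R\lesssim m$. For $d=2$ we have $R/m\sim\tau^{5/2}p^{27}=1$.

So Lemma \ref{lem2} gives, in expectation, $\sim\d^{d/N}m$ points and $O(m)$ small triples. Keep each point independently with probability $q=c\d^{d/(2N)}$, where $c>0$ is a small constant, and then delete a point from each remaining small triple. This leaves $\gtrsim q\d^{d/N}m$ points on average. They are distinct as soon as there are three of them, since a repeated point would give a small triple. Hence $n_d(\d)\gtrsim\d^{3d/(2N)}m$, which is enough.
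\end{proof}

It remains to prove the lemmas.

\begin{proof}[Proof of Lemma \ref{lem1}]
Let $F=\F_{p^3}$, which we identify with $\F_p^3$, and let $\Nm,\Tr:F\to\F_p$ be the norm and the trace. The map $x^\#=x^{p+p^2}$ is quadratic over $\F_p$ and vanishes only at $0$. All non-degenerate alternating forms in a given dimension are equivalent, so we may identify $\F_p^8$ with $\F_p\times F\times F\times\F_p$ in such a way that
\[
\omega\big((r,x,y,s),(r',x',y',s')\big)=rs'-r's-\Tr(xy'-x'y).
\]
Let $u(x)=(1,x,x^\#,\Nm x)$. Expanding the product of the three conjugates of $x'-x$ gives
\begin{equation}\label{eq:ovoid}
\omega(u(x),u(x'))=\Nm(x'-x).
\end{equation}
For $x\in F$, $y\in\F_p$ and $z=(z_0,z_1,z_2,z_3)\in(\F_p^\times)^4$, put $t=(z_1,z_2,z_3)/z_0\in F$ and consider the point
\[
\left(\frac{u(x)}{z_0},\ \frac{u(x)}{z_1},\ \frac{u(x)}{z_2},\ \frac{u(x)}{z_3},\ (0,t,t^\#,y)\right).
\]
Let $X$ be the set of these points. A point $a\in X$ determines its parameters $x_a,y_a,z_a,t_a$, so $|X|=p^4(p-1)^4$.

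We first prove (i). Let $a,b,c\in X$ be independent and uniformly random, and write $\kappa_i=\kappa(a_i,b_i,c_i)$. We need to show that $\E\prod_i\kappa_i\lesssim p^{-2}$. By (\ref{eq:ovoid}), the four equations $A(a_i,b_i,c_i)=0$ with $i\le3$ are equivalent to the following relation in $\F_p^4$:
\begin{equation}\label{eq:relation}
\Nm(x_c-x_b)z_a+\Nm(x_a-x_c)z_b+\Nm(x_b-x_a)z_c=0.
\end{equation}
The last area is
\[
f:=A(a_4,b_4,c_4)=\Nm(t_b-t_a)+\Nm(t_c-t_b)+\Nm(t_a-t_c).
\]
If $t_b-t_a=\lambda h$ and $t_c-t_b=\mu h$ with $\lambda,\mu\in\F_p$, then $f=-3\lambda\mu(\lambda+\mu)\Nm h$. So $f\ne0$ whenever $t_a,t_b,t_c$ are distinct and collinear. In particular, $f$ is a non-zero cubic polynomial in the coordinates of $t_a,t_b,t_c$, and $\Pr[f=0]\lesssim1/p$. The variables $y_a,y_b,y_c$ affect only $\kappa_4$, and the average of $\kappa_4$ over them is at most $2p\cdot1_{f=0}$.

Consider the event $x_a=x_b=x_c$, which has probability $p^{-6}$. On this event we have $\kappa_i\le p(1+p1_{E_i})$ for $i\le3$, where $E_i$ is the event that $z_a,z_b,z_c$ agree in coordinate $i$. Expanding the product, we see that its contribution to $\E\prod_i\kappa_i$ is
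\[
\lesssim p^{-6}\cdot p^5\Big(\Pr[f=0]+\sum_{\emptyset\ne I\subset\{0,1,2,3\}}p^{|I|}(p-1)^{-2|I|}\Big)\lesssim p^{-2}.
\]

Outside of this event we have $\kappa_i\le p$ for $i\le3$. So it is enough to show that, with probability $O(p^{-7})$, the elements $x_a,x_b,x_c$ are not all equal, (\ref{eq:relation}) holds and $f=0$. In this situation the relation (\ref{eq:relation}) is non-trivial, so $t_a,t_b,t_c$ are collinear. As $f=0$, two of them coincide, say $t_a=t_b$. There are two cases.
\begin{itemize}
\item Suppose that $t_c\ne t_a$. Then $z_b$ is a multiple of $z_a$ and $z_c$ is not, so (\ref{eq:relation}) forces $x_a=x_b$. The norm is an odd function, so the other two coefficients in (\ref{eq:relation}) are opposite and non-zero. Hence $z_a=z_b$. The probability that $(x_a,z_a)=(x_b,z_b)$ is $O(p^{-7})$.
\item Suppose that $t_a=t_b=t_c$, which has probability $O(p^{-6})$. Given all the $x$'s and $t$'s, the zeroth coordinates of $z_a,z_b,z_c$ are independent and uniform in $\F_p^\times$. They satisfy the non-trivial linear equation given by (\ref{eq:relation}) with probability $O(1/p)$.
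\end{itemize}
This proves (i).

For (ii) we use the following fact:
\begin{equation}\label{eq:cap}
\text{if }\sum_{j=1}^3\mu_j(1,x_j,x_j^\#)=0\text{ with }\mu_j\in\F_p,\text{ then all }x_j\text{ with }\mu_j\ne0\text{ are equal.}
\end{equation}
This is clear if some $\mu_j$ is zero. Otherwise $x_1=x_3+\mu_2h$ and $x_2=x_3-\mu_1h$ for some $h\in F$. Then $0=\sum\mu_jx_j^\#=-\mu_1\mu_2\mu_3h^\#$, so $h=0$.

Write (\ref{eq:ratio}) as $(\alpha_i-\beta_i)a_i+\beta_ib_i-\alpha_ic_i=0$. For each $i$ the three coefficients sum to zero and at most one of them vanishes. Each of the points $a,b,c$ has a zero coefficient for at most $k$ values of $i$. We count the possible parameters.

The equation with $i=4$ leaves $p^2$ choices for $(y_a,y_b,y_c)$. By (\ref{eq:cap}) it also forces two of the $t$'s to be equal. By symmetry we may assume that $t_a=t_b$, at the cost of a factor of $3$. Then there are at most $p^5$ choices for $(z_a,z_b)$. They determine coordinate $i$ of $z_c$ unless the coefficient of $c_i$ vanishes. If this happens for some $i\le3$, then $a_i=b_i$ and so $z_a=z_b$. Thus there are at most $p^{4+\max(1,k)}$ choices for $(z_a,z_b,z_c)$. Finally, (\ref{eq:cap}) applied to the equations with $i\le3$ shows that $x_a=x_b=x_c$, unless the same point has a zero coefficient in all four of them. In that case $k\ge4$ and two of the $x$'s are equal.

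Altogether we get $S\lesssim p^{9+\max(1,k)}$ for $k\le3$ and $S\lesssim p^{12+k}$ for $k\ge4$. This gives (ii), except when $k=0$ and $\rho_0\ne\rho_1$. In that case (\ref{eq:cap}) gives $t_a=t_b=t_c$, so $z_b=z_a/\xi$ and $z_c=z_a/\xi'$ for some scalars $\xi,\xi'$. By (\ref{eq:ratio}) we have $\beta_i(\xi-1)=\alpha_i(\xi'-1)$ for $i=0,1$. Hence $\xi=\xi'=1$ and $S\le p^9$.
\end{proof}

To prove Lemma \ref{lem2} we need some standard facts about number fields. Let $K$ be the subfield of degree $N$ in the $\ell$-th cyclotomic field. It is cyclic, and it is totally real because $N$ is odd. Fix a generator $\sigma$ of its Galois group and an embedding $\iota:K\to\R$. For $j=1,\ldots,N$, the $j$-th real place of $K$ is $\iota\circ\sigma^j$. A prime $p\equiv1\pmod\ell$ splits completely in $K$. Since $N\ge5$, we can fix five distinct primes $\mathfrak p_0,\ldots,\mathfrak p_4$ above $p$, each with completion $\Q_p$.

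Let $\A$ be the ring of adeles of $K$. We use Lebesgue measure at the real places, and at a finite place $\nu$ we give the ring of integers $O_\nu$ measure one. The absolute values $|\cdot|_\nu$ are normalized so that multiplication by $\alpha$ scales the measure by $|\alpha|_\nu$.

For $\rho=(\alpha:\beta)\in\PP^1(K)$ let $\|\alpha,\beta\|_\nu=\max(|\alpha|_\nu,|\beta|_\nu)$ and let $H(\rho)=\prod_\nu\|\alpha,\beta\|_\nu$ be the height. By Schanuel's theorem \cite{S}, there are $O(T^2)$ points of height at most $T$. Therefore
\begin{equation}\label{eq:schanuel}
\sum_{\rho\in\PP^1(K)}H(\rho)^{-s}<\infty\qquad\text{for }s>2.
\end{equation}
For distinct $\rho=(\alpha:\beta)$ and $\rho'=(\alpha':\beta')$ put
\[
D_\nu(\rho,\rho')=\frac{|\alpha\beta'-\alpha'\beta|_\nu}{\|\alpha,\beta\|_\nu\|\alpha',\beta'\|_\nu}.
\]
This is at most $1$ at finite places and at most $2$ at real places. So the product formula gives, for any set of places $J$,
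\begin{equation}\label{eq:liouville}
\prod_{\nu\in J}D_\nu(\rho,\rho')\gtrsim\frac1{H(\rho)H(\rho')}.
\end{equation}
Degenerate ratios have height one. Since $N$ is prime, a ratio $\rho\notin\PP^1(\Q)$ has $N$ distinct conjugates, all of the same height.

Choose $g\in\SP_8(\A)/\SP_8(K)$ according to the invariant probability measure. Then choose $\xi\in\A^8/gK^8$ uniformly and let $\Lambda=gK^8+\xi$. Let $\mathcal I$ be the set of pairs $v,w\in gK^8$ which are linearly independent over $K$ and satisfy $\omega(v,w)=0$. We use Siegel's mean value formula in the form given by Weil \cite{W1,W2}: there are constants $C_0,C_1,C_2\in(0,\infty)$, depending only on $K$, such that for non-negative Borel functions $\Phi$ we have
\begin{align}
\E\sum_{a\in\Lambda}\Phi(a)&=C_0\int\Phi(a)\,da,\label{eq:mean0}\\
\E\sum_{a\in\Lambda}\ \sum_{0\ne v\in gK^8}\Phi(a,v)&=C_1\iint\Phi(a,v)\,da\,dv,\label{eq:mean1}\\
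\E\sum_{a\in\Lambda}\ \sum_{(v,w)\in\mathcal I}\Phi(a,v,w)&=C_2\iint\Phi(a,v,w)\,da\,d\mu(v,w).\label{eq:mean2}
\end{align}
Here $\mu=\prod_\nu\mu_\nu$, where $\mu_\nu$ is the invariant measure $dv\,dw/d\omega$ on $\{\omega(v,w)=0\}\subset K_\nu^{16}$. In other words, the $\mu_\nu$-measure of a region is the density at $0$ of the pushforward of its volume under $\omega$.

Let us recall why these formulas hold. Averaging over $\xi$ turns the sum over $a$ into an integral. By Witt's theorem, $\SP_8$ acts transitively on non-zero vectors and on independent pairs with $\omega(v,w)=0$. The stabilizers are extensions of $\SP_6$ and $\SP_4$ by unipotent groups, so their adelic quotients have finite volume. Unfolding the average over $g$ then gives a constant multiple of the invariant measure on the adelic orbit.

\begin{proof}[Proof of Lemma \ref{lem2}]
Let $e=d/2$. For $a\in\A^8$ let $a^{(j)}\in\R^8$ be its component at the $j$-th real place. Call the first two coordinates of each of $a^{(1)},\ldots,a^{(e)}$ \emph{long}, and call the other $8N-d$ real coordinates \emph{short}. Let $W$ be the set of $a\in\A^8$ such that
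\begin{itemize}
\item the long coordinates lie in $[0,1/\d]$ and the short ones lie in $[0,1/10]$;
\item $a$ is integral at all finite places, and $(a\bmod\mathfrak p_0,\ldots,a\bmod\mathfrak p_4)\in X$.
\end{itemize}
The measure of $W$ is $\sim\d^{-d}|X|p^{-40}\sim\d^{-d}p^{-32}$. Let $\bar a\in\R^{8N}$ be the real part of $a$ with the long coordinates multiplied by $\d$, and let $\pi(a)\in\R^d$ consist of the long coordinates of $\bar a$.

Put $\eta=\d^{d/N}$. Choose $r\in[-1,8N+1]$, $\theta\in[-1,1]^8$ and $\theta_0\in[-2,2]$ uniformly, independently of each other and of $\Lambda$. Let $Y$ be the set of $a\in\Lambda\cap W$ which satisfy
\begin{align}
\big||\bar a|^2-r\big|&\le\eta,\label{eq:sphere}\\
\big||a^{(N)}|^2+\theta\cdot a^{(N)}+\theta_0\big|&\le\tau,\label{eq:shell}
\end{align}
and let $P$ be the multiset $\pi(Y)$. A point of $W$ satisfies these two conditions with probability $\sim\eta\tau$. So (\ref{eq:mean0}) gives the required value of $\E|P|$.

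Suppose that $a,b,c\in Y$ are distinct and their projections form a $\d$-small triple. Since $g$ preserves $\omega$, the area $A(a,b,c)$ belongs to $K$. It is integral at all finite places. At each real place, the long coordinates contribute at most $1/5$ to it and the short ones contribute at most $8/100$. So it is an algebraic integer whose norm has absolute value less than one, that is,
\[
A(a,b,c)=0.
\]
Thus either $(b-a,c-a)\in\mathcal I$, or $(a,b,c)=(a,a+\alpha v,a+\beta v)$ for a non-zero $v\in gK^8$ and a non-degenerate ratio $\rho=(\alpha:\beta)\in\PP^1(K)$. We fix one representative $(\alpha,\beta)$ for each $\rho$ and count three types of triples.

\medskip
\noindent\emph{Independent differences.} We apply (\ref{eq:mean2}) with $b=a+v$ and $c=a+w$, ignoring the condition (\ref{eq:sphere}). The integral is a product of factors at the finite places and a real factor.

Consider a finite place other than $\mathfrak p_0,\ldots,\mathfrak p_4$, with residue field of size $q$. The vectors $v\in O_\nu^8$ of valuation $j$ have measure $(1-q^{-8})q^{-8j}$. For such $v$ and uniform $w\in O_\nu^8$, the density of $\omega(v,w)$ at $0$ is $q^j$. So the local factor is $(1-q^{-8})/(1-q^{-7})$, and the product of these factors converges.

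At $\mathfrak p_i$, fix the residues $a_i,b_i,c_i\in\F_p^8$. If they are not all equal, then $A(a,b,c)$ is uniformly distributed in a coset of $p\Z_p$. If they are all equal, then $v,w\in p\Z_p^8$, and the density of $\omega(v,w)$ at $0$ is at most $2p^2$ by the previous computation. In both cases these residues contribute at most $2p^{-24}\kappa(a_i,b_i,c_i)$. By Lemma \ref{lem1}(i), the five primes together contribute
\[
\lesssim p^{-120}\cdot p^{-2}|X|^3\le p^{-98}.
\]

Now consider the $N$-th real place, where all coordinates are short. If $a,a+v,a+w$ satisfy (\ref{eq:shell}), then $\theta\cdot v^{(N)}$ and $\theta\cdot w^{(N)}$ lie in prescribed intervals of length $4\tau$. Given $\theta$, the number $\theta_0$ lies in an interval of length $2\tau$. This has probability $\lesssim\tau^3/|v^{(N)}\wedge w^{(N)}|$. So this place contributes
\[
\lesssim\tau^3\int_{|v|\le1}\frac1{|v|^2}\int_{\omega(v,w)=0,\ |w|\le1}\frac{dw}{\operatorname{dist}(w,\R v)}\,dv\lesssim\tau^3,
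\]
where $v\in\R^8$ and $dw$ is Lebesgue measure on a seven-dimensional hyperplane.

At each of the other real places, the part of $\omega(v,w)$ coming from the short coordinates has bounded density, since $1/|v|$ is locally integrable in $\R^6$ and $\R^8$. After integrating out the short coordinates, we are left with at most a constant times Lebesgue measure on the long parts $a',v',w'\in[-1/\d,1/\d]^d$. For a $\d$-small triple we have $|v'\wedge w'|\le1$, and the measure of this set is
\[
\lesssim\d^{-d}\int_{|v'|\lesssim1/\d}\d^{-1}|v'|^{1-d}\,dv'\lesssim\d^{-d-2}.
\]
So the expected number of small triples of this type is $\lesssim\tau^3\d^{-d-2}p^{-98}$.

\medskip
\noindent\emph{Rational ratios.} If a quadratic polynomial is bounded by $s$ in absolute value at three distinct real points $\lambda_1,\lambda_2,\lambda_3$, then by Lagrange interpolation its leading coefficient is at most
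\begin{equation}\label{eq:lagrange}
s\sum_{i=1}^3\prod_{j\ne i}|\lambda_i-\lambda_j|^{-1}.
\end{equation}
Let $\rho\in\PP^1(\Q)$ be represented by coprime integers $\alpha,\beta$, and put $h=\max(|\alpha|,|\beta|)$. If $a,a+\alpha v,a+\beta v\in Y$, then $v$ is integral at all finite places and $|\bar v|\lesssim1/h$. By (\ref{eq:sphere}) and (\ref{eq:lagrange}), applied to the polynomial $|\bar a+\lambda\bar v|^2-r$ at $\lambda=0,\alpha,\beta$, we also have $|\bar v|^2\le3\eta$. So by (\ref{eq:mean1}) the expected number of such triples is
\[
\lesssim\d^{-2d}\min(\eta^{1/2},1/h)^{8N}\le\d^{-2d}\eta^{2N}h^{-4N}=h^{-4N}.
\]
The sum over all rational ratios is $O(1)$.

\medskip
\noindent\emph{Irrational ratios.} Fix $\rho\notin\PP^1(\Q)$ and write $H=H(\rho)$. In the integral (\ref{eq:mean1}), rescale $v$ at each place $\nu$ by whichever of $\alpha,\beta$ is larger at $\nu$. This produces a factor $H^{-8}$ and replaces $(\alpha,\beta)$ by a proportional pair $(\alpha_\nu,\beta_\nu)$ with $\|\alpha_\nu,\beta_\nu\|_\nu=1$. At each place the new $v$ is equal to $b-a$ or to $c-a$. So it is integral at all finite places, and $\bar v\in[-1,1]^{8N}$.

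Let $\rho_i\in\PP^1(\F_p)$ be the reduction of $\rho$ modulo $\mathfrak p_i$, and let $S=S(\rho_0,\ldots,\rho_4)$. The residues of $a,b,c$ at the five primes satisfy (\ref{eq:ratio}), and they determine the residues of $a$ and $v$. So the finite places contribute at most $Sp^{-80}$.

Suppose first that $d\ge4$. Write $\pi(v)=(u_1,\ldots,u_e)$ with $u_j\in[-1,1]^2$, and let $(\alpha_j,\beta_j)$ be the normalized pair at the $j$-th real place. Two sides of the projected triangle are $(\alpha_ju_j)_{j\le e}$ and $(\beta_ju_j)_{j\le e}$. If the triangle is $\d$-small, then by looking at $2\times2$ minors we get
\[
|\alpha_i\beta_j-\alpha_j\beta_i|\,|u_i|\,|u_j|\lesssim\d^2\qquad\text{for }1\le i<j\le e.
\]
The first factor is $D_\nu(\rho,\sigma^{j-i}\rho)$, where $\nu$ is the $i$-th real place. Multiply these inequalities over the $e$ pairs $(1,2),\ldots,(e-1,e),(1,e)$; for $e=2$ the same pair is used twice. Applying (\ref{eq:liouville}) once with $\rho'=\sigma\rho$ and once with $\rho'=\sigma^{e-1}\rho$, we obtain
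\[
|u_1|^2\cdots|u_e|^2\lesssim\d^dH^4.
\]
For uniform $u_j\in[-1,1]^2$ the variable $|u_j|^2$ has bounded density. So the set of such $(u_1,\ldots,u_e)$ has measure $\lesssim\d^dH^4\log^d(2/\d)$. Using only the trivial bound $S\le|X|^3\le p^{24}$, the expected number of small triples with ratio $\rho$ is
\[
\lesssim H^{-8}\cdot p^{-56}\cdot\d^{-2d}\cdot\d^dH^4\log^d(2/\d)=H^{-4}R.
\]

Now suppose that $d=2$. We claim that $S\lesssim p^9H^2$. If a degenerate ratio occurs $k$ times among the $\rho_i$, then (\ref{eq:liouville}) gives $H\gtrsim p^k$. If $\rho_0=\rho_1$, let $\sigma'\ne1$ be the automorphism taking $\mathfrak p_1$ to $\mathfrak p_0$. Then $\rho$ and $\sigma'\rho$ have the same reduction modulo $\mathfrak p_0$, and (\ref{eq:liouville}) gives $H^2\gtrsim p$. The claim now follows from Lemma \ref{lem1}(ii).

By (\ref{eq:liouville}) applied to the degenerate ratios, the real numbers $0,\alpha_N,\beta_N$ are at distance $\gtrsim1/H$ from each other. Two of these three distances are at least $1/2$. So (\ref{eq:shell}) and (\ref{eq:lagrange}) imply that $|v^{(N)}|^2\lesssim\tau H$. Moreover, $a^{(N)}$ and $a^{(N)}+v^{(N)}$ both satisfy (\ref{eq:shell}) with probability $\lesssim\tau^2/|v^{(N)}|$. Integrating over $v^{(N)}\in\R^8$, we see that the $N$-th real place contributes $\lesssim\tau^2(\tau H)^{7/2}$. The other real places contribute $\lesssim\d^{-4}$. So the expected number of triples with ratio $\rho$ is
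\[
\lesssim H^{-8}\cdot p^{-71}H^2\cdot\d^{-4}\cdot\tau^{11/2}H^{7/2}=H^{-5/2}R.
\]

In both cases the sum over irrational ratios is $O(R)$ by (\ref{eq:schanuel}). Adding up the three types of triples proves the lemma.
\end{proof}

\end{document}
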